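\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\Hyp}{\mathbf H}

\begin{document}
\title[Flexibility of embeddings of rank one lattices]{Flexibility of quasi-isometric embeddings of non-uniform lattices in rank one}
\author{Claude}
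\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every lattice in $\SO(n,1)$ embeds quasi-isometrically in every non-uniform lattice in $\SO(n+1,1)$. Together with Schwartz's theorem, this decides exactly when a real hyperbolic lattice embeds in a non-uniform one. The same flexibility holds for $\SU(n,1)$ and $\Sp(n,1)$ once the target has large enough dimension. So the geometric superrigidity theorem of Fisher and Nguyen fails in rank one, even for the superrigid quaternionic lattices. An appendix shows that every lattice in $\SL(n,\RR)$, $n\ge3$, embeds quasi-isometrically in $\SL(2n-1,\ZZ)$.
\end{abstract}
\maketitle

\section{Introduction}

By the theorems of Mostow and Prasad, isomorphisms between lattices are usually algebraic. By those of Margulis and Corlette, so are homomorphisms from lattices in higher rank groups and in $\Sp(n,1)$. Gromov's program asks how much of this survives for maps that only coarsely respect word metrics.

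\begin{definition}
A map $\varphi$ between metric spaces is a \emph{quasi-isometric embedding} if there is $C\ge1$ with
\[C^{-1}d(a,b)-C\le d(\varphi(a),\varphi(b))\le Cd(a,b)+C\]
for all $a,b$. It is a \emph{quasi-isometry} if its image is also coarsely dense. Lattices always carry word metrics.
\end{definition}

For quasi-isometries of non-uniform lattices, rigidity survives intact. This is due to Eskin \cite{Esk} in higher rank and to Schwartz \cite{Sch} in rank one.

\begin{theorem}[Schwartz]\label{thm:schwartz}
Let $X$ be a rank one symmetric space other than the real hyperbolic plane. If two non-uniform lattices in $\Isom(X)$ are quasi-isometric, then one is commensurable to a conjugate of the other.
\end{theorem}

Building on work of Fisher and Whyte \cite{FW}, Fisher and Nguyen \cite{FN} found a counterpart of superrigidity. They consider non-uniform lattices in simple groups of the same real rank, at least $2$. Under hypotheses on Weyl chamber patterns and on compact orbits, they show that every quasi-isometric embedding is at bounded distance from a homomorphism defined on a finite index subgroup. For instance, this applies to $\SO(n,p)<\SO(n+1,p)$ when $n\ge p\ge2$ and $n+p\ge7$.

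The remaining case of equal rank is rank one. Here the cusps are the source of Schwartz's rigidity, and an embedding must still send every cusp of rank at least two to a cusp. One might therefore expect some arithmetic relation between the two lattices to persist. We show that none does.

\begin{theorem}\label{thm:main}
Let $\KK\in\{\RR,\mathbb C,\mathbb H\}$ and $n\ge2$. There is an integer $m_0=m_0(\KK,n)$, with
\[m_0(\RR,n)=n+1,\]
such that the following holds for all $m\ge m_0$. Every lattice $\Gamma<\Isom(\Hyp^n_\KK)$ embeds quasi-isometrically in every non-uniform lattice $\Lambda<\Isom(\Hyp^m_\KK)$. If $\Gamma$ is non-uniform, there are uncountably many such embeddings, no two at bounded distance.
\end{theorem}

In the real case the dimension is optimal, and we obtain a classification.

\begin{corollary}\label{cor:class}
Let $\Gamma<\Isom(\Hyp^n_\RR)$ and $\Lambda<\Isom(\Hyp^m_\RR)$ be lattices, with $n\ge3$ and $\Lambda$ non-uniform. Then $\Gamma$ embeds quasi-isometrically in $\Lambda$ if and only if either $n<m$, or $n=m$ and $\Gamma$ is commensurable to a conjugate of $\Lambda$.
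\end{corollary}

For example, the single group $\SO(4,1;\ZZ)$ contains a quasi-isometric copy of every finite volume hyperbolic $3$-manifold group, arithmetic or not. Since there are only countably many homomorphisms from finite index subgroups of $\Gamma$ to $\Lambda$, we also get the following contrast with Corlette's theorem \cite{Cor}.

\begin{corollary}
Let $n\ge2$ and $m\ge m_0(\mathbb H,n)$. For any non-uniform lattices $\Gamma<\Sp(n,1)$ and $\Lambda<\Sp(m,1)$, some quasi-isometric embedding $\Gamma\to\Lambda$ is not at bounded distance from any homomorphism defined on a finite index subgroup.
\end{corollary}

Rigidity also fails in higher rank if the rank is allowed to grow enough. The appendix embeds every lattice of $\SL(n,\RR)$, $n\ge3$, in $\SL(2n-1,\ZZ)$. It shows that $2n-1$ is optimal for one class of embeddings, but it does not treat general ones. We leave the following open.

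\begin{question}
Can one take $m_0=n+1$ over $\mathbb C$ and $\mathbb H$? For $n\ge3$, is every quasi-isometric embedding $\SL(n,\ZZ)\to\SL(n+1,\ZZ)$ close to a homomorphism on a finite index subgroup?
\end{question}

\noindent\textbf{Plan of the proof and relation to earlier work.}
We construct a map $f$ between the boundaries of the symmetric spaces. It must send each cusp of $\Gamma$ to a cusp of $\Lambda$ of the correct size, and must keep away from all other cusps of $\Lambda$. Section \ref{sec:criterion} turns such a map into an embedding of lattices. The general correspondence between boundary maps and maps of relatively hyperbolic spaces is due to Mackay and Sisto \cite{MS2}. The additional point here is that the sizes come out correctly if one always aims at the largest nearby cusp.

Cusps occur at every place and scale, so $f$ must be perturbed at every place and scale, and the distortions threaten to accumulate. They are summable if $f$ is a snowflake map, one which expands small distances more than large ones. But a snowflake map distorts horospheres polynomially, and then it does not respect word metrics. We therefore use a snowflake whose exponent varies, and tends to $1$ inside the horoballs.

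Section \ref{sec:corrugate} builds such a map $\RR^{n-1}\to\RR^n$ by the corrugations of Nash and Kuiper \cite{Nash,Kui}, with the mollification scheme of Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}. Snowflake hypersurfaces were constructed earlier by Bishop \cite{Bis} and by David and Toro \cite{DT}. Section \ref{sec:match} perturbs the map to match the cusps. Unwanted cusps are avoided one scale at a time, as in Schmidt's game \cite{Schm}. Over $\mathbb C$ and $\mathbb H$ the boundary is non-abelian and these perturbations are unavailable. Section \ref{sec:nonabelian} instead combines Assouad's use of orthogonal bumps \cite{Ass} with the insertion of an exact similarity at each cusp.

The closest earlier existence results are also due to Mackay and Sisto. Their hyperbolic planes \cite{MS1} give Theorem \ref{thm:main} for closed surface groups. In \cite{MS2}, extending Bonk and Schramm \cite{BS}, they embed groups hyperbolic relative to virtually nilpotent subgroups in some truncated real hyperbolic space, with polynomial distortion. In Theorem \ref{thm:main} the distortion is linear, the target horoballs are prescribed, and in the real case the codimension is one.

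\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$.

Let $N=\KK^{n-1}\times\Imag\KK$, with product
\[(z,v)(z',v')=(z+z',\,v+v'+2\Imag\langle z,z'\rangle)\]
and dilations $\delta_t(z,v)=(tz,t^2v)$. The Cygan metric is $d(x,y)=(|z|^4+|v|^2)^{1/4}$, where $(z,v)=x^{-1}y$. It is left invariant and doubling, and any $x,y$ are joined by a curve of length $\lesssim d(x,y)$. For $\KK=\RR$ it is the Euclidean metric.

In horospherical coordinates (see \cite{KP}), $X=\Hyp^n_\KK$ is $N\times(0,\infty)$ with
\[\cosh\dist\big((x,r),(y,s)\big)=\frac{\big||z|^2+r^2+s^2+v\big|}{2rs},\qquad (z,v)=x^{-1}y.\]
Its curvature is at most $-1$, and
\begin{equation}\label{eq:dist}
e^{\dist((x,r),(y,s))}\asymp\frac{\max(d(x,y),r,s)^2}{rs},\qquad \dist\big((x,r),(y,r)\big)\le\frac{d(x,y)}r.
\end{equation}
Likewise $Y=\Hyp^m_\KK=N'\times(0,\infty)$, and we regard $N$ as a subgroup of $N'$.

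The horoball of \emph{height} $s_p$ at $p\in N$ is $B_p=\{D_p>1\}$, where
\[D_p(x,r)=\frac{s_pr}{\big||z|^2+r^2+v\big|},\qquad (z,v)=p^{-1}x.\]
The function $\log D_p$ is the signed distance to the horosphere. We have $D_p(p,r)=s_p/r$ and
\begin{equation}\label{eq:D}
\frac{s_pr}{2R^2}\le D_p(x,r)\le\frac{s_pr}{R^2},\qquad R=\max(d(x,p),r).
\end{equation}

For $A\ge1$, an \emph{$A$-separated packing} consists of the horoball $\{r>1\}$ and horoballs $B_p$, $p\in P\subset N$, all at mutual distance at least $A$. The set $P$ may be empty. Then $s_p\le e^{-A}$, and for $p\ne p'$
\begin{equation}\label{eq:sep}
D_pD_{p'}\le e^{-A},\qquad d(p,p')^2\ge e^As_ps_{p'}.
\end{equation}
The second inequality follows from the first at $(p,r)$, as $r\to0$. Put
\[h=\max\big(0,\sup\nolimits_{p\in P}\log D_p\big),\qquad D(x,r)=\max(e^{h(x,r)},r).\]
Both $h$ and $\log D$ are $1$-Lipschitz. The complement of the packing is $\Omega=\{D=1\}$, and we give it the path metric $d_\Omega$.

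\begin{lemma}\label{lem:formula}
For $a,b\in\Omega$ we have $d_\Omega(a,b)\asymp\int_{[a,b]}D$, where $[a,b]$ is the geodesic in $X$.
\end{lemma}

\begin{proof}
Let $\pi$ be the nearest point projection to $[a,b]$. At a point $\zeta\in\Omega$ at distance $R$ from $[a,b]$, the map $\pi$ contracts lengths by at least $\cosh R$, while $D(\pi\zeta)\le e^R\le2\cosh R$. Hence $\int_{[a,b]}D\le2d_\Omega(a,b)$.

Conversely, replace each passage of $[a,b]$ through a horoball by a path on the horosphere. To compare lengths, move that horoball to $\{r>1\}$, so that the endpoints are $(x,1)$ and $(y,1)$. If $d(x,y)\le1$, the two lengths are comparable by compactness. Otherwise there is a horospherical path of length $\lesssim d(x,y)$. By \eqref{eq:dist} and hyperbolicity the geodesic passes boundedly close to $(x,d(x,y))$, so the passage contributes $\gtrsim d(x,y)$ to the integral.
\end{proof}

Fix a non-uniform lattice $\Lambda<\Isom(Y)$. After conjugation it preserves a $1$-separated packing and acts cocompactly on the complement $\Omega'$. We call the base points $q\in N'$ of this packing \emph{cusps}, and write $t_q$, $D'_q$, $D'$ for the analogues of $s_p$, $D_p$, $D$. Cusps are dense in $N'$. By \eqref{eq:sep}, every closed ball of positive radius contains a cusp of greatest height.

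\begin{lemma}\label{lem:dense}
For each $H$ there is $c>0$ with the following property. If $D'(y,\rho)\le H$ and $q$ is a highest cusp in the closed ball $B(y,\rho)$, then $c\rho\le t_q\le2H\rho$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{eq:D}. Let $g$ be the composition of a dilation and a translation taking $(e,1)$ to $(y,\rho)$. Since $\Lambda$ is cocompact on $\{D'\le H\}$, we have $g\in\Lambda g_0$ with $g_0$ in a fixed compact set. The image of the packing under $g^{-1}$ equals its image under $g_0^{-1}$. It contains a horoball based in the open unit ball, and this persists when $g_0$ is perturbed. By compactness, one such horoball has height at least a uniform $c>0$.
\end{proof}

We now define the variable snowflake. Given a packing of $X$ and parameters $0<\tau_0<1$ and $0<\eta\le1$, put $\alpha=1-\tau_0$ and
\[\tau=\tau_0e^{-\eta h},\qquad \kappa(x,r)=\exp\int_{\min(r,1)}^1\tau(x,t)\frac{dt}t,\qquad \omega(x,r)=r\kappa(x,r).\]
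We call $\omega$ the \emph{gauge}. It will be the size of the image of the ball $B(x,r)$. Write $\omega_p=\omega(p,s_p)$.

\begin{lemma}\label{lem:gauge}
Let $M\ge1$. With constants depending only on $\tau_0$, $\eta$ and $M$:
\begin{enumerate}
\item[(G1)] $(R/r)^\alpha\le\omega(x,R)/\omega(x,r)\le R/r$ for $r\le R$;
\item[(G2)] $\omega(y,r)\le3\omega(x,r)$ if $d(x,y)\le r$;
\item[(G3)] $\omega(x,r)/r\asymp\omega_p/s_p$ if $D_p(x,r)\ge1/M$;
\item[(G4)] $r\asymp r'$ if $\omega(x,r)=\omega(y,r')$ and $d(x,y)\le Mr$.
\end{enumerate}
\end{lemma}

\begin{proof}
(G1) holds because $0\le\tau\le\tau_0$. As $\tau$ is $1$-Lipschitz, \eqref{eq:dist} gives $|\log\kappa(x,r)-\log\kappa(y,r)|\le d(x,y)/r$. This proves (G2), and (G4) follows from (G1) and (G2).

For (G3) let $R=\max(d(x,p),r)$, so that $R\le Ms_p$. For $r\le t\le R$, \eqref{eq:D} gives $D_p(x,t)\ge t/(2Mr)$, hence $\tau(x,t)\le(2Mr/t)^\eta$. So $\kappa(x,r)\asymp\kappa(x,R)\asymp\kappa(p,R)$. Finally $\tau(p,t)\le(t/s_p)^\eta$, so $\kappa(p,R)\asymp\kappa(p,s_p)$.
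\end{proof}

\section{Mapping horoballs to horoballs}\label{sec:criterion}

\begin{definition}
Let $L\ge2$. A map $f:N\to N'$ is \emph{$L$-adapted} if:
\begin{enumerate}
\item[(F1)] $L^{-1}\omega(x,d(x,y))\le d(f(x),f(y))\le L\omega(x,d(x,y))$ for all $x\ne y$;
\item[(F2)] for each $p\in P$, the point $f(p)$ is a highest cusp in some closed ball of radius between $\omega_p/L$ and $L\omega_p$;
\item[(F3)] if $D_p(x,r)\le1/L$ for all $p\in P$, and $q$ is a cusp with $t_q\ge L\omega(x,r)$, then $d(f(x),q)\ge\omega(x,r)/L$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:criterion}
Given $\tau_0,\eta,L$ and $\Lambda$, the following holds for all large $A$. If the packing of $X$ is $A$-separated and $f$ is $L$-adapted, then
\[F(x,r)=(f(x),\omega(x,r))\]
is a quasi-isometric embedding $X\to Y$ with $D'\circ F\asymp D$. Its restriction to $\Omega$ is at bounded distance from a quasi-isometric embedding $(\Omega,d_\Omega)\to(\Omega',d_{\Omega'})$.
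\end{proposition}

\begin{proof}
No constant below depends on $A$.

\emph{Step 1: distances.} Let $R=\max(d(x,y),r,s)$. By (F1) and (G2), the corresponding maximum for $F(x,r)$ and $F(y,s)$ is $\asymp\omega(x,R)\asymp\omega(y,R)$. So
\[e^{\dist(F(x,r),F(y,s))}\asymp\frac{\omega(x,R)}{\omega(x,r)}\cdot\frac{\omega(y,R)}{\omega(y,s)}.\]
By (G1) and \eqref{eq:dist}, $F$ is a quasi-isometric embedding.

\emph{Step 2: matched horoballs.} Put $m_p=t_{f(p)}/\omega_p$. We claim that
\begin{equation}\label{eq:matched}
D_p\lesssim m_p^{-1}\,D'_{f(p)}\circ F\lesssim\max(D_p,D_p^\alpha).
\end{equation}
With $R=\max(d(x,p),r)$, we have
\[D_p(x,r)\asymp\frac{s_p}R\cdot\frac rR,\qquad m_p^{-1}D'_{f(p)}(F(x,r))\asymp\frac{\omega(p,s_p)}{\omega(p,R)}\cdot\frac{\omega(x,r)}{\omega(x,R)}.\]
If $R\ge s_p$, apply (G1) to both factors. If $R<s_p$, put $r_0=R^2/s_p$. Then (G3) applies to $(p,R)$ and to $(x,t)$ for $r_0\le t\le R$. So the two displayed quantities are comparable when $r\ge r_0$. When $r<r_0$ they are comparable to $r/r_0$ and $\omega(x,r)/\omega(x,r_0)$ respectively, and (G1) applies again.

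\emph{Step 3: deep points of the image.} Suppose that $\zeta=(x,r)$ and $D'_q(F\zeta)>2L^2$ for some cusp $q$. Let $u=d(f(x),q)$ and $R=\max(u,\omega(\zeta))$. Choose $\zeta'=(x,r')$, $r'\ge r$, with $\omega(\zeta')=\max(\omega(\zeta),2Lu)$. Then $R\le\omega(\zeta')\le2LR$.

By \eqref{eq:D} we have $t_q>2L^2R\ge L\omega(\zeta')$. Also $u<\omega(\zeta')/L$. So (F3) provides $p\in P$ satisfying the first of the inequalities
\begin{equation}\label{eq:deep}
D_p(\zeta')>\frac1L,\qquad D'_q(F\zeta')\ge\frac1{8L^2}\,\frac{\omega(\zeta')}{\omega(\zeta)}\,D'_q(F\zeta).
\end{equation}
The second follows from \eqref{eq:D}.

Suppose in addition that $c\le m_p\le1/c$ for this $p$. We claim that
\begin{equation}\label{eq:conseq}
D_p(\zeta)\ge c',\qquad D'_q(F\zeta)\le D(\zeta)/c',
\end{equation}
where $c'>0$ depends only on $c,\tau_0,\eta,L$. If $q=f(p)$, both follow from \eqref{eq:matched}. Otherwise \eqref{eq:sep} and \eqref{eq:matched} give
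\[D'_q(F\zeta')\le1/D'_{f(p)}(F\zeta')\lesssim1/c.\]
By \eqref{eq:deep}, both $D'_q(F\zeta)$ and $\omega(\zeta')/\omega(\zeta)$ are then $\lesssim1/c$. By (G1) this bounds $\dist(\zeta,\zeta')$, and \eqref{eq:conseq} follows.

\emph{Step 4: heights.} For $p\in P$ put $\zeta_p=(p,Ls_p)$. We may assume $e^A\ge2L^2$, so $\omega(\zeta_p)\le1$. If $B(y,\rho)$ is the ball in (F2), then $(y,\rho)$ is at bounded distance from $F\zeta_p$. So Lemma \ref{lem:dense} gives $c>0$ such that
\begin{equation}\label{eq:implies}
D'(F\zeta_p)\le2L^2\quad\Longrightarrow\quad c\le m_p\le1/c.
\end{equation}
Let $c'$ correspond to this $c$, and take $A$ so large that $e^{-A}<c'/L$.

We prove $D'(F\zeta_p)\le2L^2$ by induction on $\lfloor\log_2(1/s_p)\rfloor$. If it fails, Step 3 gives $r'\ge Ls_p$ and $p'\in P$ with $D_{p'}(p,r')>1/L$. Since $D_p(p,r')=s_p/r'\le1/L$, we have $p'\ne p$. Then \eqref{eq:sep} gives $s_p/r'\le Le^{-A}$, while \eqref{eq:D} gives $s_{p'}>r'/L$. Hence $s_{p'}>2s_p$. By induction and \eqref{eq:implies} we may apply \eqref{eq:conseq} to $p'$. This gives $D_p(\zeta_p)D_{p'}(\zeta_p)\ge c'/L$, contradicting \eqref{eq:sep}. Thus $c\le m_p\le1/c$ for all $p$.

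\emph{Step 5: conclusion.} For $r\ge1$, both $D(x,r)$ and $D'(F(x,r))$ equal $r$. For $r<1$, \eqref{eq:matched} gives $D'\circ F\gtrsim D$ and \eqref{eq:conseq} gives $D'\circ F\lesssim D$. In particular $F|_\Omega$ is at bounded distance from a map $\bar F:\Omega\to\Omega'$.

Given $a,b\in\Omega$, let $\zeta_j$ be the points of $[a,b]$ at integer distance from $a$. By the Morse lemma, the quasi-geodesic $(F\zeta_j)$ is at bounded Hausdorff distance from $[\bar Fa,\bar Fb]$. Since $\log D$ and $\log D'$ are Lipschitz,
\[1+\int_{[a,b]}D\asymp\sum_jD(\zeta_j)\asymp\sum_jD'(F\zeta_j)\asymp1+\int_{[\bar Fa,\bar Fb]}D'.\]
Lemma \ref{lem:formula} finishes the proof.
\end{proof}

It remains to construct adapted maps with $\tau_0,\eta,L$ independent of $A$.

\section{Corrugating the boundary}\label{sec:corrugate}

In this section and the next, $\KK=\RR$ and $N=\RR^k$ with $k=n-1$. A map $f$ from $\RR^k$ to a Euclidean space is \emph{$\epsilon$-flat} if for each $(x,r)$ there is a linear isometric embedding $U$ with
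\[|f(y)-f(x)-\kappa(x,r)U(y-x)|\le\epsilon\,\omega(x,r)\quad\text{whenever }|y-x|\le r.\]
Taking $r=|y-x|$ shows that $|f(y)-f(x)|/\omega(x,|y-x|)$ lies in $[1-\epsilon,1+\epsilon]$.

\begin{proposition}\label{prop:flat}
For each $\epsilon>0$ there are $\eta$ and $\tau_0\le1/2$, depending only on $k$ and $\epsilon$, with the following property. For every packing there is an $\epsilon$-flat map $f_*:\RR^k\to\RR^{k+1}$ at bounded distance from the inclusion.
\end{proposition}

\begin{proof}
Let $\nu=k(k+1)/2$. There are unit vectors $e_1,\dots,e_\nu$, linear forms $L_i$ and a number $b>0$ such that
\[S=\sum_iL_i(S)e_ie_i^T\ \text{ for all symmetric }S,\qquad L_i(S)\ge b\ \text{ if }\|S-I\|\le b.\]
Indeed, take a basis of the symmetric matrices consisting of positive matrices of rank one, and change coordinates so that its sum is $I$.

We choose a small $\beta>0$, put $\lambda=\eta=\beta^{\nu+2}$, and then choose $\tau_0$ small. Implied constants depend only on $k$ and on the order of the derivative being estimated. Put
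\[r_j=\lambda^j,\qquad\kappa_j=\kappa(\cdot,r_j),\qquad\theta_j=\kappa_{j+1}^2/\kappa_j^2-1.\]
Then $\theta_j\le\bar\theta:=\lambda^{-2\tau_0}-1$, which tends to $0$ with $\tau_0$.

The function $\log\tau$ is $\eta$-Lipschitz and $\eta\log(1/\lambda)$ is small. Hence $\theta_j\asymp\tau(\cdot,r_j)\log(1/\lambda)$. Moreover $\theta_{j+1}(x)$, and $\theta_j(y)$ for $|y-x|\le r_j$, are within a factor $2$ of $\theta_j(x)$. Also, almost everywhere,
\[|\nabla_x\log\kappa(x,r)|\le\int_r^\infty\eta\,\tau(x,r)\Big(\frac tr\Big)^\eta\frac{dt}{t^2}\le\frac{2\eta\,\tau(x,r)}r.\]
Since $\eta=\lambda$, this gives
\begin{equation}\label{eq:gradk}
|\nabla\log\kappa_j|+|\nabla\log\kappa_{j+1}|\lesssim\theta_j/r_j.
\end{equation}

Write $G(f)=(\nabla f)^T\nabla f$ for the induced metric. Starting from the inclusion $f_0$, we construct smooth maps $f_j$ satisfying, pointwise,
\begin{equation}\label{eq:induct}
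\|G(f_j)-\kappa_j^2I\|\le b\kappa_j^2\theta_j,\qquad|\nabla^2f_j|\le\kappa_j\theta_j^{1/2}/r_j.
\end{equation}
Suppose $f_j$ is given. Abbreviate $\kappa=\kappa_j$ and $\theta=\theta_j$, and put $\ell_i=\beta^{i+1}r_j$.

\emph{Mollification.} Let $\chi$ be a standard even mollifier of radius $\ell_0$. Put
\[g_0=f_j*\chi,\qquad S=(\kappa_{j+1}^2I-G(f_j))*\chi,\qquad a_i=L_i(S)^{1/2}.\]
By \eqref{eq:induct}, the tensor being mollified is $\kappa^2\theta(I+E)$ with $\|E\|\le b$. So $L_i(S)\asymp\kappa^2\theta$, and $|\nabla^la_i|\lesssim\kappa\theta^{1/2}\ell_0^{-l}$ for $l\ge0$.

The difference $G(f_j)*\chi-G(g_0)$ is a covariance of $\nabla f_j$ over a ball of radius $\ell_0$. By \eqref{eq:induct} it is $O(\beta^2\kappa^2\theta)$. Together with \eqref{eq:gradk}, this gives the case $i=0$ of
\begin{equation}\label{eq:step}
\begin{gathered}
G(g_i)+\sum_{i'>i}a_{i'}^2e_{i'}e_{i'}^T=\kappa_{j+1}^2I+O\big((\beta+\theta)\kappa^2\theta\big),\\
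|\nabla^lg_i|\lesssim\kappa\theta^{1/2}\ell_i^{1-l}\quad(l\ge2).
\end{gathered}
\end{equation}

\emph{Corrugation.} Suppose $g=g_{i-1}$ satisfies \eqref{eq:step}. Then $G(g)=\kappa^2(I+O(\theta))$, so $g$ is an immersion. Let $\mathbf n$ be its unit normal, and let $\xi=\nabla g\,G(g)^{-1}e_i$. Then $|\xi|\lesssim1/\kappa$, and
\[|\nabla^l\mathbf n|+\kappa|\nabla^l\xi|\lesssim\theta^{1/2}\ell_{i-1}^{-l}\qquad(l\ge1).\]
With $a=a_i$ and $t=\langle e_i,x\rangle/\ell_i$, define
\[g_i=g+\ell_i\Big(\sqrt2\,a\sin t\;\mathbf n-\frac{a^2}4\sin2t\;\xi\Big).\]
The bounds on $\nabla^lg_i$ follow from the product rule. Further, $\nabla g_i=\nabla g+we_i^T+E$, where
\begin{align*}
w&=\sqrt2\,a\cos t\;\mathbf n-\tfrac12a^2\cos2t\;\xi,\\
E&=\ell_i\big(\sqrt2\sin t\,\nabla(a\mathbf n)-\tfrac14\sin2t\,\nabla(a^2\xi)\big).
\end{align*}
Here $|w|\lesssim\kappa\theta^{1/2}$ and $|E|\lesssim\beta\kappa\theta^{1/2}$. Because $(\nabla g)^T\mathbf n=0$, we also have $|(\nabla g)^TE|\lesssim\beta\kappa^2\theta$. Next,
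\[(\nabla g)^Tw=-\tfrac12a^2\cos2t\;e_i,\qquad|w|^2=2a^2\cos^2t+O(\kappa^2\theta^2).\]
Since $2\cos^2t-\cos2t=1$, we obtain
\[G(g_i)=G(g)+a^2e_ie_i^T+O\big((\beta+\theta)\kappa^2\theta\big).\]
This proves \eqref{eq:step} for $i$.

Put $f_{j+1}=g_\nu$. As $1/\ell_\nu=\beta/r_{j+1}$, \eqref{eq:step} implies \eqref{eq:induct} for $j+1$ once $\beta$ and $\bar\theta$ are small in terms of $k$.

\emph{The limit.} The construction gives $|f_{j+1}-f_j|\lesssim\bar\theta^{1/2}\kappa_jr_j$. So the $f_j$ converge to a map $f_*$ with $|f_*-f_j|\lesssim\bar\theta^{1/2}\kappa_jr_j$.

Let $r_{j+1}<r\le r_j$. By \eqref{eq:induct} and polar decomposition, $\nabla f_j(x)=\kappa(x,r)(U+O(\bar\theta))$ with $U$ isometric. For $|y-x|\le r$, Taylor's formula gives
\[|f_*(y)-f_*(x)-\kappa(x,r)U(y-x)|\lesssim\bar\theta^{1/2}\lambda^{-1}\omega(x,r).\]
For $r>1$ the same holds with $U$ the inclusion. So $f_*$ is $\epsilon$-flat when $\tau_0$ is small.
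\end{proof}

\section{Matching cusps in codimension one}\label{sec:match}

\begin{proposition}\label{prop:real}
Let $\KK=\RR$ and $m>n$. There are $\tau_0,\eta,L$, depending only on $n$, such that for all large $A$ every $A$-separated packing admits an $L$-adapted map at bounded distance from the inclusion.
\end{proposition}

Fix $\tau_0,\eta$ and $f_*:\RR^k\to\RR^{k+1}\subset\RR^{m-1}$ from Proposition \ref{prop:flat} with $\epsilon=1/20$. Put $\rho_i=20^{-i}$ for $i\ge0$, and now define $r_i(x)$ by $\omega(x,r_i(x))=\rho_i$. By (G1), $20\le r_i/r_{i+1}\le400$.

Let $0<\gamma\le1/200$. A \emph{bump of level $i$}, with center $x$ and vector $w$, is a map
\[y\mapsto\min\Big(1,\max\Big(0,2-\frac{|y-x|}{r_{i+1}(x)}\Big)\Big)w,\]
where we require $|w|\le3\gamma\rho_i$ and $h(x,r_i(x))\le10$. The next lemma is the reason for using a snowflake.

\begin{lemma}\label{lem:bumps}
Suppose $\gamma$ is small in terms of $k$. Consider a family of bumps in which at most two of each level are non-zero at any point. Then the sum of $f_*$ and these bumps is $\frac1{10}$-flat.
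\end{lemma}

\begin{proof}
Let $|y-x|\le r$. It suffices to show that the total change of the bumps from $x$ to $y$ is $\lesssim\gamma\omega(x,r)$. By symmetry and (G2), we need only consider the bumps that are non-zero at $x$. Those with $\rho_i\le\omega(x,r)$ contribute $\lesssim\gamma\omega(x,r)$.

Consider a remaining bump, of level $i$, so that $r_i(x)>r$. By (G4), its radius is comparable to $r_i(x)$, and $h(x,r_i(x))$ is bounded. So it contributes
\[\lesssim\gamma\rho_i\,r/r_i(x)=\gamma\,\kappa(x,r_i(x))\,r.\]
Since $\tau$ is bounded below near $(x,r_i(x))$, we have $\kappa(x,r_{i+1}(x))\ge(1+c)\kappa(x,r_i(x))$ with $c=c(k)>0$. Thus the numbers $\kappa(x,r_i(x))$ grow geometrically along the levels that occur. They are at most $\kappa(x,r)$, so their sum is $\lesssim\kappa(x,r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:real}]
Fix $\gamma$ as in the lemma. For $p\in P$ let $i(p)$ be the first $i$ with $\rho_i<\omega_p/6$. Then $\omega_p\le120\rho_{i(p)}$, so $h(p,r_{i(p)}(p))\le2\log120<10$.

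By \eqref{eq:sep}, (G1) and (G2), distinct $p,p'$ satisfy $\omega(p,|p-p'|)\gtrsim e^{A/4}\min(\omega_p,\omega_{p'})$. So for large $A$,
\begin{equation}\label{eq:apart}
|p-p'|>r_{i(p)}(p)\quad\text{if }p'\ne p\text{ and }i(p')\le i(p).
\end{equation}

Starting from $f_*$, we add bumps in rounds $i=0,1,2,\dots$, each having two steps. We write $f$ for the current map. The bumps of one step will have disjoint supports, so by induction and Lemma \ref{lem:bumps}, $f$ is always $\frac1{10}$-flat. Call $x$ \emph{active} in round $i$ if $h(x,r_i(x))=0$.

\emph{First step: avoiding.} Consider each cusp $q$ with $t_q\ge\rho_i$ for which some active $x$ has $|f(x)-q|<\gamma\rho_i$, and choose one such $x$. Define $r'\le r_{i+1}(x)$ by $\omega(x,r')=10\gamma\rho_i$. Let $\mathbf n$ be a unit vector normal to the image of the isometry $U$ given by flatness at $(x,r')$. Add the bump of level $i$ with center $x$ and vector $3\gamma\rho_i\mathbf n$.

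Before and after this step, the support of the bump is mapped within $\rho_i/4$ of $q$. The cusps of height at least $\rho_i$ are $\rho_i$-separated. So the supports are disjoint, and a bump made for one such cusp brings no point close to another.

If $|y-x|\le r'$, flatness shows that the new value of $\langle f(y)-q,\mathbf n\rangle$ is at least $(3-1-1)\gamma\rho_i$. If $|y-x|>r'$, the old value of $|f(y)-q|$ was at least $8\gamma\rho_i$, so the new one is at least $5\gamma\rho_i$. Hence after this step
\begin{equation}\label{eq:clear}
|f(y)-q|\ge\gamma\rho_i\quad\text{for all active $y$ and all $q$ with }t_q\ge\rho_i.
\end{equation}

\emph{Second step: hitting.} For each $p$ with $i(p)=i$, let $q(p)$ be a highest cusp in the closed ball $B(f(p),\gamma\rho_i/4)$. Add the bump of level $i$ with center $p$ and vector $q(p)-f(p)$. These bumps have disjoint supports by \eqref{eq:apart}.

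Now let $f$ be the limit map. It is at bounded distance from the inclusion, and it is $\frac1{10}$-flat. So (F1) holds.

For (F2) we check that $f(p)$ does not move after round $i(p)$. Later hitting bumps vanish at $p$ by \eqref{eq:apart}. Suppose an avoiding bump of level $i$ and center $x$ is non-zero at $p$. Then $|x-p|\le r_i(x)$. Since $x$ is active, \eqref{eq:D} gives $s_p\le2r_i(x)$. Hence $\omega_p\le6\rho_i$ by (G1) and (G2), so $i<i(p)$. Thus $f(p)=q(p)$.

For (F3), let $(x,r)$ and $q$ be as in that condition, with $L\ge400$. Choose $i$ with $\rho_i\le\omega(x,r)<20\rho_i$. Then $1\le r/r_i(x)\le400$, so $x$ is active in round $i$. All moves made after \eqref{eq:clear} total at most $(\frac14+\frac{13}{4\cdot19})\gamma\rho_i<\gamma\rho_i/2$. So $|f(x)-q|\ge\gamma\omega(x,r)/40$.
\end{proof}

\section{The complex and quaternionic cases}\label{sec:nonabelian}

\begin{proposition}\label{prop:general}
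For each $\KK$ and $n$ there are $m_0,\tau_0,\eta,L$ with the following property. If $m\ge m_0$ and $A$ is large, then every $A$-separated packing admits an $L$-adapted map at bounded distance from the inclusion.
\end{proposition}

In this section, implied constants may depend on $\KK$, $n$ and the parameters already chosen. They never depend on $m$, on $\Lambda$ or on the packing.

\subsection{Derivatives and parameters}
For $(z,v)\in N'$ put $|(z,v)|_\rho=|z|/\rho+|v|/\rho^2$. For a map $f:N\to N'$ with locally Lipschitz coordinates, put
\[\Lip_\rho f(x)=\limsup_{y\to x}\frac{|f(x)^{-1}f(y)|_\rho}{d(x,y)}.\]
For $\mu\le1$ and pointwise products $fg$, the group law gives
\begin{equation}\label{eq:lip}
\Lip_{\mu\rho}f\le\mu^{-2}\Lip_\rho f,\qquad\Lip_\rho(fg)\le(1+4|g|_\rho)\Lip_\rho f+\Lip_\rho g.
\end{equation}
Suppose $\Lip_\rho f\le a/d(x,y)$ along a curve of length $\lesssim d(x,y)$ from $x$ to $y$. Integrating first the $z$ coordinate and then the $v$ coordinate gives
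\begin{equation}\label{eq:integrate}
d(f(x),f(y))\lesssim(a+\sqrt a)\rho.
\end{equation}

Let $\sigma$ be a bounded positive $1$-Lipschitz function on $N$. Take a maximal disjoint family of balls $B(x_b,\sigma(x_b)/100)$. The \emph{inner balls} $B(x_b,\sigma(x_b)/20)$ cover $N$. By doubling, the \emph{outer balls} $B(x_b,\sigma(x_b)/10)$ have multiplicity at most some $C_0$ depending only on $N$. Let $\phi_b:N\to[0,1]$ be a $20/\sigma(x_b)$-Lipschitz function equal to $1$ on the inner ball and $0$ off the outer ball.

Choose $\mu\in(0,1)$ and then $\alpha\in(0,1)$ so that, with $\lambda=\mu^{1/\alpha}$,
\begin{equation}\label{eq:param}
(C_0+4)\frac\mu{1-\mu}\le\frac1{10},\qquad(1+4C_0)\mu^{-2}\lambda\le\frac12.
\end{equation}
Use the gauge with $\tau_0=1-\alpha$ and $\eta=1$. Put $\rho_i=\mu^i$, and define $r_i(x)$ by $\omega(x,r_i(x))=\rho_i$. Then $\lambda\le r_i/r_{i-1}\le\mu$. The ratio equals $\lambda$ if the vertical segment between these two heights meets no $B_p$.

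In round $i$ we use the cover associated with
\[\sigma(x)=\inf_y\big(r_i(y)+d(x,y)\big).\]
By (G4), $r_i\lesssim\sigma\le r_i$.

Let $J$ be a large constant, to be fixed below, and let $i(p)$ be the last $i$ with $r_i(p)\ge Js_p$. For large $A$ we have $i(p)\ge1$, and $Js_p\le r_{i(p)}(p)<Js_p/\lambda$. For $i\ge i(p)$ define the \emph{frozen set}
\[Z_{i,p}=\{x:(x,r)\in B_p\text{ for some }r<r_i(x)\},\qquad Z_i=\bigcup_{i(p)\le i}Z_{i,p}.\]
The set $Z_{i,p}$ is open, contains $p$, lies in $B(p,s_p)$, and decreases with $i$. We need two facts.

\begin{enumerate}
\item[(Z1)] If $x\notin Z_{i-1}$, then $r_i(x)=\lambda r_{i-1}(x)$.
\item[(Z2)] If $i\ge i(p)$ and $d(x,Z_{i,p})\lesssim r_i(x)$, then $(x,r_i(x))$ is at bounded distance from $B_p$. The bound may depend on $J$.
\end{enumerate}

For (Z1), suppose the vertical segment meets $B_p$. Then $d(x,p)$ and $r_i(x)$ are less than $s_p$. By (G4), for large $J$ this forces $r_i(p)<Js_p$. So $i(p)\le i-1$ and $x\in Z_{i-1,p}$.

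For (Z2), (G4) lets us assume $x\in Z_{i,p}$. If $r_i(x)\le d(x,p)$, then \eqref{eq:D} gives $D_p(x,r_i(x))\ge1/2$. Otherwise $r_i(x)\asymp r_i(p)<Js_p/\lambda$, and \eqref{eq:D} again bounds $D_p(x,r_i(x))$ below.

\subsection{The construction}
Let $f_0$ be the inclusion. Round $i\ge1$ produces $f_i$ from $f_{i-1}$ in two steps.

\emph{First step: inserting.} For each $p$ with $i(p)=i$, put $y_p=f_{i-1}(p)$, and let $q(p)$ be a highest cusp in the closed ball $B(y_p,\rho_i)$. Define the similarity
\[S_p(x)=q(p)\,\delta_{\omega_p/s_p}(p^{-1}x).\]
Let $\psi:N\to[0,1]$ be $1/s_p$-Lipschitz, equal to $1$ on $B(p,s_p)$ and to $0$ off $B(p,2s_p)$. On the latter ball replace $f_{i-1}$ by
\[y_p\cdot\big[(1-\psi)\,y_p^{-1}f_{i-1}+\psi\,y_p^{-1}S_p\big],\]
where the convex combination is taken in the coordinates $(z,v)$. By (Z2), for large $A$ these balls are disjoint from each other and from the frozen sets $Z_{i,p'}$ with $p'\ne p$. Call the resulting map $\tilde f_i$.

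\emph{Second step: pushing.} Call an index $b$ \emph{free} if its outer ball misses $Z_i$. For unit vectors $w_b\in\KK^{m-1}$ to be chosen later, put
\[g_i=\Big(\rho_i\sum_{b\text{ free}}\phi_bw_b,\ 0\Big),\qquad f_i=\tilde f_i\,g_i.\]
By construction, $f_i=S_p$ on $Z_{i,p}$ for all $i\ge i(p)$.

\begin{lemma}\label{lem:control}
If $J$ is large and then $A$ is large, the following hold for any choice of the unit vectors:
\[d(f_i,f_{i-1})\le(C_0+4)\rho_i,\qquad\Lip_{\rho_i}\tilde f_i+\Lip_{\rho_i}f_i\lesssim1/r_i.\]
\end{lemma}

\begin{proof}
Put $\ell_i=r_i\Lip_{\rho_i}f_i$, so that $\ell_0\le1$. We have $|g_i|_{\rho_i}\le C_0$ and $r_i\Lip_{\rho_i}g_i\le C_1$, where $C_1\ge1$ does not depend on $J$.

Call round $i$ \emph{exceptional} for $x$ if $x\in Z_{i-1}$, or if $d(x,p)\le2s_p$ for some $p$ with $i(p)=i$. In any other round, \eqref{eq:lip}, \eqref{eq:param} and (Z1) give
\begin{equation}\label{eq:contract}
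\ell_i(x)\le\tfrac12\ell_{i-1}(x)+C_1.
\end{equation}
We prove by induction that $\ell_i\le C_2$, for a constant $C_2\ge2C_1$ depending on $J$ but not on $A$. Only exceptional rounds need attention.

If $x\in Z_{i-1,p}$, then $f_{i-1}=S_p$ near $x$. So
\[\ell_{i-1}(x)\le\frac{\omega_p}{s_p}\cdot\frac{r_{i-1}(x)}{\rho_{i-1}},\]
which is bounded in terms of $J$ by (Z2) and (G3). By (Z2) and separation, no insertion takes place near $x$ in round $i$. So \eqref{eq:lip} bounds $\ell_i(x)$ in terms of $J$.

Now let $i=i(p)$, and let $d(x,p)\le r_i(p)$. If $i'<i$ is exceptional for $x$, then by (Z2) the point $(x,r_{i'}(x))$ is at bounded distance from a horoball other than $B_p$. Hence $(i-i')\log(1/\lambda)\ge A-O(1)$. For large $A$, \eqref{eq:contract} therefore gives $\ell_{i-1}(x)\le3C_1$.

By \eqref{eq:integrate}, on $B(p,2s_p)$ we have $d(f_{i-1},y_p)\lesssim J^{-1/2}\rho_{i-1}$, with a constant independent of $J$. Fix $J$ so large that this distance is at most $\rho_i$. Since $\omega_p\le\rho_i$, we also have $d(S_p,y_p)\le3\rho_i$ there. Cygan balls about the identity are convex in the coordinates $(z,v)$. So the insertion moves each value by at most $4\rho_i$.

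For maps into the ball of radius $3\rho_i$ about the identity, $\Lip_{\rho_i}$ is comparable to the ordinary pointwise Lipschitz constant for the norm $|\cdot|_{\rho_i}$. Hence $\Lip_{\rho_i}\tilde f_i\lesssim1/s_p\lesssim J/r_i$ on the closed ball $B(p,2s_p)$. Now \eqref{eq:lip} bounds $\ell_i$ there in terms of $J$.

This closes the induction, and the same estimates bound $\Lip_{\rho_i}\tilde f_i$. Finally, pushing moves each value by at most $C_0\rho_i$.
\end{proof}

By \eqref{eq:param}, the maps $f_i$ converge to a map $f$ with $d(f,f_i)\le\rho_i/10$ for all $i\ge0$.

\subsection{Choosing the directions}
By Lemma \ref{lem:control} and \eqref{eq:integrate}, the image of an outer ball under $\tilde f_i$ has diameter $\lesssim\rho_i$. So by \eqref{eq:sep} there is a constant $T$ such that at most one cusp $q_b$ of height at least $T\rho_i$ lies within $2C_0\rho_i$ of this image.

Let $M\ge1$ be a constant to be fixed below, and put $W_b=B(x_b,Mr_i(x_b))$. Write $z(\cdot)$ for the first coordinate on $N'$. We choose the $w_b$ one at a time so that, for the real inner product, $w_b$ is orthogonal to:
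\begin{enumerate}
\item $w_{b'}$, for every free $b'\ne b$ whose outer ball meets $W_b$;
\item a $\rho_i/10$-dense subset of $\{z(\tilde f_i(y))-z(\tilde f_i(x_b)):y\in W_b\}$;
\item $z(q_b)-z(\tilde f_i(x_b))$, if $q_b$ exists.
\end{enumerate}
By (G4) and doubling, each $b$ is involved in boundedly many conditions of type (1). By Lemma \ref{lem:control}, the subset in (2) can be taken to be the image of a net of bounded cardinality. These bounds depend on $M$ but not on $m$. So the choice is possible once $m\ge m_0$.

Suppose $x$ lies in the inner ball of a free $b$ in round $i$. Taking inner products with $w_b$ and using $d(f,f_i)\le\rho_i/10$, we find
\begin{align}
d(f(x),f(y))&\ge\rho_i/2&&\text{for $y\in W_b$ outside the outer ball of $b$},\label{eq:far1}\\
d(f(x),q)&\ge\rho_i/2&&\text{for every cusp $q$ with }t_q\ge T\rho_i.\label{eq:far2}
\end{align}
For $q\ne q_b$, the second inequality follows directly from the definition of $q_b$.

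\begin{proof}[Proof of Proposition \ref{prop:general}]
Since $p\in Z_{i,p}$ for all $i\ge i(p)$, we have $f(p)=q(p)$. As $\rho_{i(p)}\asymp\omega_p$, this gives (F2).

For (F3), choose $i$ with $\rho_i\le\omega(x,r)<\rho_{i-1}$. If $L$ is large, (Z2) shows that any $b$ whose inner ball contains $x$ is free. So \eqref{eq:far2} applies.

For (F1), let $R=d(x,y)$. The case $R\ge1$ follows from $d(f,f_0)\le1/10$, so let $R<1$. For the upper bound, choose $i$ with $r_{i+1}(x)<R\le r_i(x)$. Lemma \ref{lem:control}, (G4) and \eqref{eq:integrate} give $d(f(x),f(y))\lesssim\rho_i\asymp\omega(x,R)$.

For the lower bound, let $M_0$ be a large constant, and choose $i$ with
\[\rho_i\le\omega(x,R)/M_0<\rho_{i-1}.\]
By (G1) and (G2), the ratios $R/r_i(x)$ and $R/r_i(y)$ are at least $M_0/3$, and are bounded in terms of $M_0$. Choose $M$ large in terms of $M_0$. If $x$ or $y$ lies in the inner ball of a free index, then \eqref{eq:far1} gives the bound.

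Otherwise there are $x',y'\in Z_i$ with $d(x,x')\le r_i(x)$ and $d(y,y')\le r_i(y)$. By (Z2), for large $A$ they lie in the same $Z_{i,p}$. Then (Z2) and (G3) give
\[d(f_i(x'),f_i(y'))=\frac{\omega_p}{s_p}\,d(x',y')\gtrsim\frac{\rho_i}{r_i(x)}\,R\ge M_0\rho_i.\]
On the other hand, $d(f(x),f_i(x'))$ and $d(f(y),f_i(y'))$ are $\lesssim\rho_i$. The constants in these three estimates do not depend on $M_0$ or $M$. So for large $M_0$ we get $d(f(x),f(y))\ge\rho_i\asymp\omega(x,R)$.
\end{proof}

\section{Flexibility}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\tau_0,\eta,L$ from Proposition \ref{prop:real} if $\KK=\RR$, and from Proposition \ref{prop:general} otherwise. Then take $A$ large enough for that proposition and for Proposition \ref{prop:criterion}. For every $A$-separated packing of $X$, we obtain a quasi-isometric embedding $\Omega\to\Omega'$. By the Milnor--\v Svarc lemma, $\Omega'$ is quasi-isometric to $\Lambda$.

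Suppose $\Gamma$ is non-uniform. Shrink its invariant horoballs until they are $A$-separated, and conjugate so that one of them is $\{r>1\}$. Then $\Omega$ is quasi-isometric to $\Gamma$, and we have the required embedding.

To obtain many embeddings, let $u\in\mathrm O(m-1)$ act on the $z$ coordinate of $Y$. Apply the construction to $u^{-1}\Lambda u$, and compose with $u$. On the horosphere $N\times\{1\}\subset\Omega$, the resulting map is at bounded distance from $u$. So different restrictions $u|_N$ give embeddings at infinite distance from each other, and there are uncountably many restrictions.

If $\Gamma$ is uniform, take $P=\varnothing$. Then $\Omega=\{r\le1\}$ contains isometric copies of arbitrarily large balls of $X$. So the balls of $\Gamma$ embed in $\Lambda$ with uniform constants. Translate these embeddings so that they preserve the identity element, and pass to a pointwise convergent subsequence.
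\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
Sufficiency follows from Theorem \ref{thm:main}. For necessity we follow Kapovich and Lukyanenko \cite{KL}, who treat the case $\Gamma=\Lambda$. We use two known facts.
\begin{enumerate}
\item[(a)] A quasi-isometrically embedded $\RR^k$ in $\Omega'$, $k\ge2$, lies uniformly close to a boundary horosphere \cite{Sch,DS}.
\item[(b)] A coarse embedding of $\RR^k$ or $\Hyp^n_\RR$ into itself is coarsely onto, with a constant depending only on the dimension and the control functions \cite[\S3]{KL}.
\end{enumerate}
Suppose $m\le n$ and $\Gamma$ embeds in $\Lambda$. If $\Gamma$ were uniform, then $\Hyp^n_\RR\to\Omega'\subset\Hyp^m_\RR\subset\Hyp^n_\RR$ would contradict (b). So we have an embedding $\varphi:\Omega\to\Omega'$ of truncated spaces.

By (a) and (b), $m=n$, and $\varphi$ takes each boundary horosphere by a uniform quasi-isometry onto a boundary horosphere. Distinct horospheres have distinct images, since they are at infinite Hausdorff distance. Extend $\varphi$ vertically over each horoball. The extension is coarsely Lipschitz, changes $\log D$ by a bounded amount, and is a uniform quasi-isometry on each horoball by \eqref{eq:dist}.

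Two points with nearby images either lie in one horoball or both lie near $\Omega$. So the extension is a coarse embedding, and by (b) it is coarsely onto. Since it coarsely preserves $\log D$, the map $\varphi$ is coarsely onto as well. Theorem \ref{thm:schwartz} now applies.
\end{proof}

\appendix
\section{Graphs in higher rank}

Identify $X_n=\SO(n)\backslash\SL(n,\RR)$ with the positive definite symmetric matrices of determinant $1$, by polar decomposition. For $x\in X_n$ and $t\in\RR^k$ put
\[g(x,t)=\diag\big(e^{-(t_1+\dots+t_k)/n}x,\,e^{t_1},\dots,e^{t_k}\big).\]
This parametrizes a totally geodesic $X_n\times\RR^k$ in $X_{n+k}$. The existence part of the next result uses Iwasawa subgroups, as the $AN$-maps of \cite{FW} do, and generalizes the familiar hyperbolic plane in Sol.

\begin{proposition}
There exist a lattice $\Delta\subset\RR^{n+k}$ and a continuous map $t:X_n\to\RR^k$ with
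\[\inf\big\{|g(x,t(x))v|:x\in X_n,\ v\in\Delta\setminus\{0\}\big\}>0\]
if and only if $k\ge n-1$. In that case $t$ can be taken Lipschitz. Consequently, for $n\ge3$, every lattice in $\SL(n,\RR)$ embeds quasi-isometrically in $\SL(2n-1,\ZZ)$.
\end{proposition}

\begin{proof}
For existence it suffices to take $k=n-1$. Let $\Delta$ consist of the vectors $(v_1,\dots,v_n,\bar v_1,\dots,\bar v_{n-1})$, where $v_i\in\ZZ[\sqrt2]$ for $i<n$, $v_n\in\ZZ$, and the bar is Galois conjugation. Group the coordinates into the blocks $(v_i,\bar v_i)$ and $v_n$.

Let $S$ be the group of block upper triangular matrices with diagonal blocks $\diag(e^{u_i},e^{-u_i})$ and $1$. The stabilizer of $\Delta$ in $S$ contains a lattice in the unipotent radical, and contains the action of the unit $3+2\sqrt2$ on each of the first $n-1$ blocks. So $S\Delta$ is compact.

By Gram--Schmidt, each $x$ determines an upper triangular $s\in\RR_{>0}\SO(n)x$ with diagonal $(e^{u_1},\dots,e^{u_{n-1}},1)$, and $u$ is a Lipschitz function of $x$. Then $g(x,-u)$ differs by a rotation from $\diag(s,e^{-u_1},\dots,e^{-u_{n-1}})\in S$. So $t=-u$ works. Its graph is a quasi-isometric embedding of $X_n$ into a bounded neighborhood of an orbit of $\SL(\Delta)\cong\SL(2n-1,\ZZ)$. The last assertion follows because orbit maps of lattices in higher rank simple groups are quasi-isometric embeddings \cite{LMR}.

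Now let $k\le n-2$, let $\Delta$ and the continuous map $t(\cdot)$ be arbitrary, and fix $\epsilon>0$. Cover $\RR^k$ by a locally finite family of open sets $V_j$ of diameter at most $1$ and multiplicity at most $k+1$. Let $\psi_j$ be a subordinate partition of unity. By Minkowski's theorem there are non-zero vectors $(v_j',v_j'')\in\Delta\subset\RR^n\oplus\RR^k$ such that, for all $t\in V_j$,
\[|\diag(e^{t_1},\dots,e^{t_k})v_j''|\le\epsilon,\qquad e^{-(t_1+\dots+t_k)/n}|v_j'|\le C_\epsilon.\]
Let $w_j$ be a unit vector with $v_j'\in\RR w_j$. For large $M$ put
\[Q(t)=I+M\sum_j\psi_j(t)w_jw_j^T,\qquad\sigma(t)=(\det Q(t))^{1/(2n)}Q(t)^{-1/2}\in X_n.\]
The map $\sigma$ is continuous with bounded image. By Brouwer's theorem there is $x$ with $x=\sigma(t(x))$. Choose $j$ with $\psi_j(t(x))\ge1/(k+1)$. Since $\det Q\le(1+M)^{k+1}$,
\[|xw_j|^2\le(1+M)^{(k+1)/n}(k+1)/M.\]
This tends to $0$ as $M\to\infty$, because $k+1<n$. So for large $M$ the lattice $g(x,t(x))\Delta$ contains a non-zero vector of length at most $2\epsilon$.
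\end{proof}

\end{document}
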